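# Hardy's theorem for GL(3) and the cubic moment of Hardy's function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the $L$-function of every unitary cuspidal automorphic representation of $\mathrm{GL}_3$ over $\mathbb Q$ has infinitely many zeros on the critical line. We also prove that Hardy's function satisfies $\int_0^T Z(t)^3\,dt\ll T^{27/28+\varepsilon}$, which answers a question of Ivić. Both results follow from an equidistribution theorem for translates of a two-dimensional unipotent subgroup of $\mathrm{SL}_3(\mathbb R)$.

## 1. Introduction

Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_3(\mathbb A_{\mathbb Q})$ of conductor $N$, and write $L(s,\pi)=\sum\lambda_\pi(n)n^{-s}$. Twisting by $|\det|^{i\tau}$ only translates $s$, so we assume that the central character is trivial on $\mathbb R_{>0}$. Write the functional equation as $L(s,\pi)=\mathcal G(s)L(1-s,\tilde\pi)$. The function
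$$Z_\pi(t)=\mathcal G(\tfrac12+it)^{-1/2}L(\tfrac12+it,\pi),$$
defined with a continuous square root, is real-valued. The corresponding function for $\zeta(s)$ is Hardy's function $Z(t)$.

### Previous results

Hardy proved in 1914 that $\zeta(s)$ has infinitely many zeros on the critical line. In degree two, the analogue goes back to Wilton [Wi] and Epstein–Hafner–Sarnak [EHS]. To our knowledge it has not been proved for any cuspidal $L$-function of higher degree. Bober, Ge and Milinovich [BGM] estimate the integrals of $Z$-functions of degrees one and two. They point out that a bound $o(T)$ in degree three would settle this "notoriously difficult problem".

The best known results were as follows, with $e(x)=e^{2\pi ix}$.

- Kaneko and Leung [KL], improving work of Kumar, Mallesham and Singh, obtained
$$\sum_{n\le X}\lambda_\pi(n)e(\alpha n^{2/3})\ll X^{17/18+\varepsilon},\qquad \int_0^TZ_\pi(t)\,dt\ll T^{7/6+\varepsilon}.$$
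As they note, Hardy's theorem follows if $17/18$ can be replaced by any exponent below $5/6$.
- Conrey, Kwan, Lin and Turnage-Butterbaugh [CKLT], following Conrey, Iwaniec and Soundararajan, found a positive proportion of critical zeros on average over the Dirichlet twists of a self-dual $\pi$. This does not give infinitely many for any fixed $L$-function.
- In 2003 Ivić asked whether $\int_0^TZ(t)^3dt\ll T^c$ for some $c<1$ [Iv, Problem 2]. The best bound was $O(T(\log T)^{9/4})$, from the estimate for $\int|Z|^3$ of Bettin, Chandee and Radziwiłł [BCR].

### New results

Put $\theta_\pi=0$ if $\pi_\infty$ is tempered. Otherwise $\pi_\infty$ is a full principal series whose exponents have real parts $(\theta_\pi,0,-\theta_\pi)$. Kim–Sarnak and Blomer–Brumley [BB, Theorem 1] showed that $\theta_\pi\le5/14$. Set
$$\vartheta=\max(\theta_\pi,\tfrac14),\qquad \beta=\frac{25+8\vartheta}{28}\le\frac{195}{196}.$$
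We have $\beta=27/28$ whenever $\theta_\pi\le 1/4$. This includes all cuspidal symmetric square lifts from $\mathrm{GL}_2$, for which $\theta_\pi\le7/32$.

**Theorem 1.** *For every $\pi$ as above and every $\varepsilon>0$,*
$$\int_0^TZ_\pi(t)\,dt\ll_{\pi,\varepsilon}T^{\beta+\varepsilon}.$$
*For all large $T$, the function $L(s,\pi)$ has a zero $\frac12+it$ of odd order with $T\le t\le T+T^{\beta+\varepsilon}$. In particular, it has infinitely many zeros on the critical line.*

**Theorem 2.** *We have $\displaystyle\int_0^TZ(t)^3\,dt\ll_\varepsilon T^{27/28+\varepsilon}$.*

**Theorem 3.** *Fix $\alpha\in\mathbb R$ with $\alpha^3\in\mathbb Q^\times$. Then*
$$\sum_{n\le X}\lambda_\pi(n)e(\alpha n^{2/3})\ll X^{(16+4\vartheta)/21+\varepsilon},\qquad \sum_{n\le X}d_3(n)e(\alpha n^{2/3})\ll X^{17/21+\varepsilon}.$$

### Method

Let $X\asymp R^3$. We express the sum in Theorem 3, divided by $X$, through averages of a fixed automorphic form over expanding translates of a two-dimensional unipotent group $V$. These averages must be shown to be $O(R^{-1/2-\delta})$.

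Put $K=R^{2/7}$. We may first average the form over a $K\times K^3$ box in $V$. In the tempered case this reduces its $L^2$-norm to about $K^{-2}=R^{-4/7}$. The averaged form varies slowly across a certain thin tube around the translate. We prove that this tube overlaps its $\mathrm{SL}_3(\mathbb Z)$-translates no more than its volume forces. The count rests on the cubic identity (3.3) and the divisor bound.

The combination of averaging with decay of matrix coefficients is due to Venkatesh [Ve]. The use of localized vectors together with counting is in the spirit of Nelson [Ne].

Throughout, $\varepsilon$ may change from line to line, and implied constants may depend on $\varepsilon$ and on all fixed data.

## 2. An equidistribution theorem

Let $G=\mathrm{SL}_3(\mathbb R)$, and let $\Gamma$ have finite index in $\mathrm{SL}_3(\mathbb Z)$. The group $G$ and its Lie algebra act on functions on $\Gamma\backslash G$ from the right. We write $\mathcal S$ for an $L^2$-Sobolev norm of sufficiently large fixed order. For $R\ge2$ put $K=R^{2/7}$ and
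$$u(x_1,x_2,x_3)=\begin{pmatrix}1&x_1&x_3\\&1&x_2\\&&1\end{pmatrix},\qquad v(x,z)=u(x,x,z+\tfrac12x^2),\qquad \mathbf a=\operatorname{diag}(R^{-1},1,R).$$
Let $U$ be the group of all $u(x_1,x_2,x_3)$, and let $V\cong\mathbb R^2$ be the group of all $v(x,z)$. Fix a compact set $\Omega\subset U$, and put
$$\Omega_B=\{u\in\Omega:|x_1-x_2|\le B\},\qquad\text{where}\quad R^{-1}=K^{-7/2}\le B\le K^{-1}.\tag{2.1}$$

We say that a closed invariant subspace $\mathcal H\subset L^2(\Gamma\backslash G)$ satisfies $(D_\theta)$ if
$$|\langle g\phi,\phi\rangle|\ll(\|g\|\,\|g^{-1}\|)^{\theta-1}\mathcal S(\phi)^2$$
for all $g\in G$ and all smooth $\phi\in\mathcal H$.

Harish-Chandra's function satisfies $\Xi(g)\ll(\|g\|\|g^{-1}\|)^{-1+\varepsilon}$. So a tempered $\mathcal H$ satisfies $(D_\theta)$ for all $\theta>0$ [CHH]. For nontempered $\pi_\infty$, take absolute values in the compact model of the principal series. This bounds smooth matrix coefficients by the spherical function with parameter $(\theta_\pi,0,-\theta_\pi)$, which is at most $(\|g\|\|g^{-1}\|)^{\theta_\pi}\Xi(g)$ [Kn, Ch. VII]. Thus every copy of $\pi_\infty|_G$ satisfies $(D_\theta)$ for all $\theta>\theta_\pi$.

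**Theorem 4.** *Suppose that $\mathcal H$ satisfies $(D_\theta)$ with $\frac14<\theta<\frac12$. Let $w$ be a measurable function on $U$, supported in $\Omega_B$, such that $w\ll1$ and $w(u\,v(x,z))-w(u)\ll|x|+|z|$. Then, for smooth $\phi\in\mathcal H$,*
$$\frac1B\int_Uw(u)\phi(u\mathbf a)\,du\ll R^{-(5-4\theta)/7+\varepsilon}\mathcal S(\phi).$$

### 2.1. Averaging along $V$

Let $E_{ij}$ be the elementary matrices, and put
$$P=E_{12}+E_{23},\quad Q=E_{12}-E_{23},\quad P'=E_{21}+E_{32},\quad Q'=E_{21}-E_{32},$$
$$H=\operatorname{diag}(1,0,-1),\quad H'=\operatorname{diag}(1,-2,1).$$
Then $v(x,z)=\exp(xP+zE_{13})$. We use the scaled basis $\mathfrak B$ of $\mathfrak{sl}_3$ in the first column of this table.

| $Y\in\mathfrak B$ | $[KP,Y]$ | $[K^3E_{13},Y]$ |
|---|---|---|
| $K^3E_{13}$ | $0$ | $0$ |
| $KP$ | $0$ | $0$ |
| $Q$ | $-2KE_{13}$ | $0$ |
| $Y_1=H$ | $-KP$ | $-2K^3E_{13}$ |
| $Y_2=K^{-1}H'$ | $-3Q$ | $0$ |
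| $Y_3=K^{-2}Q'$ | $K^{-1}H'$ | $-KP$ |
| $Y_4=K^{-3}P'$ | $K^{-2}H$ | $Q$ |
| $Y_5=K^{-3}E_{31}$ | $K^{-2}Q'$ | $H$ |

Every bracket in the table is a bounded multiple of an element of $\mathfrak B$. For fixed $\chi\in C_c^\infty(\mathbb R^2)$, define
$$A_\chi\phi(g)=\iint\chi(x,z)\,\phi\big(g\,v(Kx,K^3z)\big)\,dx\,dz.$$

**Lemma 5.** *If $D$ is a product of at most five elements of $\mathfrak B$, then $\|DA_\chi\phi\|_2\ll K^{2\theta-5/2}\mathcal S(\phi)$.*

*Proof.* For $v=v(x,z)$ we have
$$\|v\|\|v^{-1}\|\gg(1+|z+\tfrac12x^2|)(1+|z-\tfrac12x^2|).$$
Rescaling $z$ by $x^2$ when $|x|\ge1$ gives $\int_{\mathbb R}(\|v\|\|v^{-1}\|)^{\theta-1}dz\ll(1+|x|)^{4\theta-2}$. Hence
$$\|A_\chi\phi\|_2^2\ll K^{-4}\int_{|x|\ll K}\int_{\mathbb R}|\langle v(x,z)\phi,\phi\rangle|\,dz\,dx\ll K^{4\theta-5}\mathcal S(\phi)^2.$$
This is the case $D=1$.

Now let $Y\in\mathfrak B$. Applying $Y$ to $A_\chi\phi$ replaces $\phi$ in the integrand by $(\operatorname{Ad}(v(Kx,K^3z))^{-1}Y)\phi$. By the table, this Lie algebra element is a combination of elements of $\mathfrak B$ whose coefficients are polynomials in $x,z$, bounded independently of $K$.

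The elements $KP$ and $K^3E_{13}$ act as $\partial_x$ and $\partial_z$, and we remove them by integrating by parts. The other six elements of $\mathfrak B$ are bounded multiples of fixed matrices. So $YA_\chi\phi$ is a combination, with bounded coefficients, of finitely many terms $A_{\chi'}\phi'$. Here $\chi'$ is fixed, and $\phi'$ is $\phi$ or a fixed derivative of $\phi$. The lemma follows by induction. ∎

### 2.2. The tube

For $t\in[0,1]^5$ put $\mathbf b(t)=\exp(t_1Y_1)\cdots\exp(t_5Y_5)$, which is lower triangular. Let
$$\mathcal T=\{u\,\mathbf a\,\mathbf b(t):u\in\Omega_B,\ t\in[0,1]^5\}.$$
This parametrization is injective. Writing $u\mathbf a\mathbf b(t)=\mathbf a(\mathbf a^{-1}u\mathbf a)\mathbf b(t)$, we see that Haar measure on $\mathcal T$ is $\asymp R^4K^{-9}\,du\,dt=K^5\,du\,dt$. Define
$$I(\gamma)=K^{-5}\operatorname{vol}(\mathcal T\cap\gamma^{-1}\mathcal T).$$

**Proposition 6.** *We have $\sum_{\gamma\in\mathrm{SL}_3(\mathbb Z)}I(\gamma)\ll B^2K^{5+\varepsilon}$.*

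We prove this in Section 3.

*Proof of Theorem 4.* Let $\Phi$ be a smooth vector in $L^2(\Gamma\backslash G)$. Apply the inequality $|f(0)|\le\int_0^1(|f|+|f'|)$ successively along $Y_1,\dots,Y_5$. This gives
$$\int_{\Omega_B}|\Phi(u\mathbf a)|\,du\ll K^{-5}\sum_D\int_{\mathcal T}|D\Phi|,$$
where $D$ runs over the products $Y_5^{\epsilon_5}\cdots Y_1^{\epsilon_1}$ with $\epsilon_i\in\{0,1\}$.

The function $g\mapsto\#\{\gamma\in\Gamma:\gamma g\in\mathcal T\}$ on $\Gamma\backslash G$ has squared $L^2$-norm $K^5\sum_{\gamma\in\Gamma}I(\gamma)\ll B^2K^{10+\varepsilon}$. By Cauchy–Schwarz,
$$\frac1B\int_{\Omega_B}|\Phi(u\mathbf a)|\,du\ll K^\varepsilon\sum_D\|D\Phi\|_2.\tag{2.2}$$

Choose $\chi$ with integral $1$. We have $\mathbf a\,v(Kx,K^3z)\,\mathbf a^{-1}=v(K^{-5/2}x,K^{-4}z)$, and right multiplication by $V$ preserves $x_1-x_2$. After enlarging $\Omega$, the hypothesis on $w$ therefore gives
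$$\int_Uw(u)\phi(u\mathbf a)\,du=\int_Uw(u)A_\chi\phi(u\mathbf a)\,du+O\Big(K^{-5/2}\int_{\Omega_B}|\phi(u\mathbf a)|\,du\Big).$$
Apply (2.2) to $A_\chi\phi$ and to $\phi$. By Lemma 5, the right side is $O(BK^{2\theta-5/2+\varepsilon}\mathcal S(\phi))$, as required. ∎

## 3. Proof of Proposition 6

### 3.1. Coordinates

We use Plücker coordinates, as in [BFG]. For $g\in G$, let $(c_1,b_1,a_1)$ be the bottom row of $g$, and let $(a_2,b_2,c_2)^{\mathsf T}$ be the first column of $g^{-1}$. These six numbers determine the coset $Ug$, and
$$c_1a_2+b_1b_2+a_1c_2=0.\tag{3.1}$$
Inversion interchanges $c_1$ and $c_2$. Put $b_i^*=b_i(g^{-1})$, so that $b_1^*=(g^{-1})_{32}$ and $b_2^*=g_{21}$. Define
$$d=c_1+c_2,\qquad \Delta=|c_1|+K|d|,\qquad h=b_1c_2+b_2c_1,\qquad h^*=h(g^{-1})=b_1^*c_1+b_2^*c_2.$$
The cofactor formula for the inverse gives
$$\begin{aligned}b_1b_2^*&=c_2+g_{22}c_1,& b_2&=-a_1b_2^*+g_{23}c_1,\\ b_2b_1^*&=c_1+(g^{-1})_{22}c_2,& b_1&=-a_2b_1^*+(g^{-1})_{12}c_2.\end{aligned}\tag{3.2}$$
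Expanding $hh^*$ and using the two identities on the left, we obtain
$$hh^*=d^3+k\,c_1c_2,\qquad k=g_{22}c_2+(g^{-1})_{22}c_1+b_1b_1^*+b_2b_2^*-3d.\tag{3.3}$$
In particular, $k$ is an integer when $g\in\mathrm{SL}_3(\mathbb Z)$.

Replacing $g$ by $g\,u(x_1,x_2,x_3)$ preserves $c_1,c_2,h^*$ and adds $c_1c_2(x_1-x_2)$ to $h$. It replaces $b_1,b_2,a_1,a_2$ by
$$\begin{aligned}p_1&=b_1+c_1x_1,& r_1&=a_1+b_1x_2+c_1x_3,\\ p_2&=b_2-c_2x_2,& r_2&=a_2-b_2x_1+c_2(x_1x_2-x_3).\end{aligned}\tag{3.4}$$

### 3.2. Size constraints

Let $\mathcal L=\{\mathbf a\,\mathbf b(t')\mathbf b(t)^{-1}\mathbf a^{-1}:t,t'\in[0,1]^5\}$. Then $\mathcal L=\mathcal L^{-1}$, and
$$I(\gamma)=I(\gamma^{-1}),\qquad I(\gamma)\ll\operatorname{meas}\{u\in\Omega_B:\gamma u\in\Omega_B\mathcal L\}.\tag{3.5}$$

**Lemma 7.** *Let $\ell\in\mathcal L$, and write $p_i=b_i(\ell)$ and $r_i=a_i(\ell)$. Then*
$$p_i\ll K^{3/2},\quad p_1-p_2\ll K^{1/2},\quad 0<r_i\asymp1,\quad r_1-r_2\ll K^{-1}.\tag{3.6}$$
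*Moreover $\Delta\ll K^4$, $|h(\ell)|+|h^*(\ell)|\ll K^{1/2}\Delta$ and $k(\ell)\ll K$.*

*Proof.* Write a lower triangular matrix as
$$\operatorname{diag}(\tau_1,\tau_2,\tau_3)\,(1+y_1E_{21}+y_2E_{32}+y_3E_{31}).$$
Each factor of $\mathbf b(t)$ satisfies
$$0<\tau_i\asymp1,\quad \tau_2=1+O(K^{-1}),\quad y_1,y_2\ll K^{-2},\quad y_1+y_2\ll K^{-3},\quad y_3\ll K^{-3}.$$
Up to constants, these conditions are stable under products and inverses. Indeed, conjugation by the diagonal part multiplies $y_1$ and $y_2$ by factors whose ratio is $\tau_2^{\pm3}=1+O(K^{-1})$.

Conjugation by $\mathbf a$ multiplies $y_1,y_2$ by $K^{7/2}$ and $y_3$ by $K^7$. In the resulting coordinates for $\ell$,
$$c_1=\tau_3y_3,\quad p_1=\tau_3y_2,\quad p_2=-\tau_2\tau_3y_1,\quad r_1=\tau_3,\quad r_2=\tau_2\tau_3.$$
This gives (3.6) and $c_1\ll K^4$. By (3.1),
$$r_1d=c_1(r_1-r_2)-p_1p_2.\tag{3.7}$$
So $d\ll K^3$ and $\Delta\ll K^4$. Also $h(\ell)=p_1d+(p_2-p_1)c_1\ll K^{1/2}\Delta$, and the same argument for $\ell^{-1}$ bounds $h^*(\ell)$.

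Finally put $\sigma=\sqrt{r_2/r_1}=1+O(K^{-1})$. We have $\ell_{22}=\sigma^2$, $b_1^*=-p_1/r_2$ and $b_2^*=-p_2/r_1$. Substituting in (3.3) and using (3.1) gives
$$k(\ell)=c_1(\sigma^{-2}+2\sigma-3)+c_2(\sigma^2+2\sigma^{-1}-3)-\Big(\frac{p_1}{\sqrt{r_2}}-\frac{p_2}{\sqrt{r_1}}\Big)^2.$$
The coefficients of $c_1$ and $c_2$ are both $3(\sigma-1)^2+O(K^{-3})$. Hence $k(\ell)\ll K^{-2}|d|+K\ll K$. ∎

If $I(\gamma)>0$, then $\gamma u=u'\ell$ for some $u,u'\in\Omega_B$ and $\ell\in\mathcal L$. So $\gamma$ and $\ell$ have the same $c_1,c_2$, and their values of $h$ and of $h^*$ differ by $O(B|c_1c_2|)$. When $c_1c_2\ne0$, Lemma 7 and (3.3) therefore give
$$|h(\gamma)|+|h^*(\gamma)|\ll K^{1/2}\Delta+B|c_1c_2|,\qquad k(\gamma)\ll K+BK^{1/2}\Delta+B^2|c_1c_2|.\tag{3.8}$$

### 3.3. Classes

Let $V(\mathbb Z)=\{u(m,m,l):m,l\in\mathbb Z\}$. Call a double coset $U(\mathbb Z)\gamma V(\mathbb Z)$ a *class*. The numbers $c_1,c_2,h$ depend only on the class.

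The $V(\mathbb Z)$-translates of $\Omega_B$ have bounded overlap. So do the $U(\mathbb Z)$-translates of $\Omega\mathcal L$, since factorization into an element of $U$ and a lower triangular matrix is unique. By (3.5), the sum of $I$ over the class of $\gamma$ is therefore $O(\tilde I)$, where
$$\tilde I=\operatorname{meas}\{u\in U:|x_1-x_2|\le B,\ \gamma u\in U\mathcal L\}.$$
On this set, the quantities (3.4) satisfy (3.6).

**Lemma 8.** *We have*

(a) *$\tilde I\ll BK^{3/2}\Delta^{-2}$ if $(c_1,c_2)\ne(0,0)$;*

(b) *$\tilde I\ll K^2\Delta^{-1}|c_1c_2|^{-1}$ if $c_1c_2\ne0$;*

(c) *$\tilde I\ll B|c|^{-3/2}(K^{1/2}+B|c|)^{-1}$ if $c_1=-c_2=c\ne0$.*

*Proof.* For fixed $x_1,x_2$, the conditions on $r_1$ and $r_1-r_2$ confine $x_3$ to an interval of length $O(1/\Delta)$. For fixed $x_1-x_2$, the conditions on $p_1$ and $p_1-p_2$ confine $x_1$ to an interval of length $O(K^{3/2}/\Delta)$. This proves (a). The pair $(p_1,p_2)$ lies in a region of area $O(K^2)$, which proves (b).

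In (c), use the variables $(p_1,p_2,r_1)$, with Jacobian $|c|^3$. The difference $p_1-p_2=c(x_1-x_2)+b_1-b_2$ lies in an interval of length $O(\min(B|c|,K^{1/2}))$. By (3.7), $p_1p_2\ll|c|/K$. For fixed $p_1-p_2$, this confines $p_1$ to a set of measure $O(\sqrt{|c|/K})$. So $\tilde I\ll|c|^{-5/2}K^{-1/2}\min(B|c|,K^{1/2})$, which is equivalent to (c). ∎

A class with $c_1\ne0$ has a representative with $0\le b_1,a_1<|c_1|$. We call such a representative *reduced*. The class is then determined by $c_1,c_2,h,b_1,a_1$.

For $c_1c_2\ne0$, put $s=\gcd(c_1,c_2)$ and
$$M(c_1,c_2)=s\sum_{s_1s_2=s}\gcd(c_1/s_1,\,c_2/s_2).$$

**Lemma 9.** *At most $M(c_1,c_2)$ classes have given $c_1,c_2,h$. For $Y\ge1$,*
$$\sum_{\Delta\le Y,\ d\ne0}M(c_1,c_2)\ll\frac{Y^{2+\varepsilon}}K,\qquad \sum_{\Delta\le Y,\ d=0}M(c_1,c_2)\ll Y^{2+\varepsilon}.$$

*Proof.* By (3.1), $s\mid b_1b_2$. So $s=s_1s_2$ with $s_i\mid b_i$. The equation
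$$\frac hs=\frac{b_1}{s_1}\frac{c_2}{s_2}+\frac{b_2}{s_2}\frac{c_1}{s_1}$$
leaves at most $\gcd(c_1/s_1,c_2/s_2)$ choices for $b_1$ modulo $c_1$. Then (3.1) leaves at most $s$ choices for $a_1$ modulo $c_1$. This proves the first claim.

Write $c_i=sc_i'$, $d=sd'$ and $\Delta=s\Delta'$. Each gcd $m$ in the definition of $M$ satisfies $m\mid s$ and $m^2\mid sc_1'c_2'$. Thus $s=ml$ with $m\mid lc_1'c_2'$. For fixed $c_1',c_2'$ and $S=Y/\Delta'$, the divisor bound gives
$$\sum_{s\le S}M(sc_1',sc_2')\ll Y^\varepsilon S\sum_{l\le S}\ \sum_{m\mid lc_1'c_2'}\frac Sl\ll\frac{Y^{2+\varepsilon}}{(|c_1'|+K|d'|)^2}.$$
For $d'\ne0$, summing over $c_1'$ gives $O(Y^{2+\varepsilon}/(K|d'|))$, and we then sum over $|d'|\le Y$. For $d'=0$, coprimality forces $c_1'=\pm1$. ∎

### 3.4. The count

We divide the $\gamma$ with $I(\gamma)>0$ into five cases. In all of them $\Delta\ll K^4$.

**Case 1: $c_1c_2\,d\,hh^*\ne0$.** By (3.3), $h$ divides the nonzero integer $d^3+kc_1c_2$. For given $c_1,c_2$, the bound (3.8) and the divisor bound leave
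$$\ll K^\varepsilon\big(K+BK^{1/2}\Delta+B^2|c_1c_2|\big)$$
possible values of $h$. Use Lemma 8(a) with the first two terms and Lemma 8(b) with the third. By Lemma 9 and dyadic summation, the contribution is
$$\ll K^\varepsilon\sum_{\Delta\ll K^4,\ d\ne0}M(c_1,c_2)\Big(\frac{BK^{5/2}}{\Delta^2}+\frac{B^2K^2}{\Delta}\Big)\ll K^\varepsilon\big(BK^{3/2}+B^2K^5\big).$$

**Case 2: $c_1c_2\ne0$ and $hh^*=0$.** Since $I(\gamma)=I(\gamma^{-1})$, we may assume that $h=0$. By Lemmas 8(a) and 9, the contribution is
$$\ll BK^{3/2}\sum_{\Delta\ll K^4}M(c_1,c_2)\Delta^{-2}\ll BK^{3/2+\varepsilon}.$$

**Case 3: $c_1=-c_2=c\ne0$ and $hh^*\ne0$.** Put $j=h/c=b_2-b_1$ and $j^*=h^*/c=b_1^*-b_2^*$. By (3.8),
$$0<|j|,|j^*|\ll J:=K^{1/2}+B|c|.$$
Right multiplication by $V(\mathbb Z)$ preserves $j$ and $j^*$, so in counting classes we may take $\gamma$ reduced.

By (3.1), $c\mid b_1(b_1+j)$. Splitting $c$ into factors dividing $b_1$ and $b_1+j$, we find $O(K^\varepsilon\gcd(c,j))$ choices for $b_1$ modulo $c$. Likewise, there are $O(K^\varepsilon\gcd(c,j^*))$ choices for $b_1^*$ modulo $c$.

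Since $a_2=a_1-b_1b_2/c$, the two identities on the right of (3.2) give
$$j\equiv a_1j^*-b_1^*\,\frac{b_1b_2}{c}\pmod c.$$
This leaves at most $\gcd(c,j^*)$ choices for $a_1$. The number of classes with given $c$ is therefore
$$\ll K^\varepsilon\sum_{0<|j|,|j^*|\ll J}\gcd(c,j)\gcd(c,j^*)^2\ll K^\varepsilon J^3.$$
By Lemma 8(c), the contribution is
$$\ll K^\varepsilon B\sum_{1\le c\ll K^4}c^{-3/2}(K+B^2c^2)\ll K^\varepsilon\big(BK+B^3K^6\big).$$

**Case 4: exactly one of $c_1,c_2$ vanishes.** By inversion we may assume that $c_2=0$. Then $b_2\mid c_1$ by (3.2), and $b_2=p_2\ll K^{3/2}$. Given $c_1$ and $b_2$, the relation $c_1\mid b_1b_2$ leaves $|b_2|$ choices for $b_1$ modulo $c_1$. There are at most $|c_1|$ choices for $a_1$. Since $\Delta\asymp K|c_1|$, Lemma 8(a) bounds the contribution by
$$\ll BK^{-1/2}\sum_{1\le b_2\ll K^{3/2}}\ \sum_{\substack{1\le c_1\ll K^4\\ b_2\mid c_1}}\frac{b_2}{c_1}\ll BK^{1+\varepsilon}.$$

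**Case 5: $c_1=c_2=0$.** Here $b_1b_2=0$ and $b_i=p_i\ll K^{3/2}$, so there are $O(K^{3/2})$ pairs $(b_1,b_2)$. For fixed $u\in\Omega_B$, the conditions $r_i\ll1$ leave $O(1)$ choices of $(a_1,a_2)$. Each resulting coset $U(\mathbb Z)\gamma$ contains $O(1)$ elements with $\gamma u\in\Omega\mathcal L$. By (3.5), the contribution is $O(BK^{3/2})$.

The total is $O(K^\varepsilon(BK^{3/2}+B^2K^5+B^3K^6))$. By (2.1), this is $O(B^2K^{5+\varepsilon})$. ∎

## 4. Proof of Theorem 3

We treat $\lambda=\lambda_\pi$ and $\lambda=d_3$ together, with $\vartheta=1/4$ for $d_3$. Put $\eta=(5-4\vartheta)/7\le4/7$. After conjugating and replacing $\pi$ by $\tilde\pi$ if necessary, we may write $\alpha=-\frac32q^{-1/3}$ with $q\in\mathbb Q_{>0}$.

### 4.1. Two standard estimates

We have $|\lambda_\pi(n)|^2\le\lambda_{\pi\times\tilde\pi}(n)$ for all $n$ [JLW]. Landau's theorem [CN, Theorem 4.1], applied to the degree nine Rankin–Selberg $L$-function, gives
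$$\sum_{n\le x}\lambda_{\pi\times\tilde\pi}(n)=c_\pi x+O(x^{4/5+\varepsilon}).$$
It follows that, for $x\asymp X$,
$$\sum_{|n-x|\ll X^{4/5}}|\lambda(n)|+\sum_{n\asymp X}\frac{|\lambda(n)|}{1+|n-x|X^{-2/3}}\ll X^{4/5+\varepsilon}.\tag{4.1}$$
For the second sum, split the range into intervals of length $X^{4/5}$. For $d_3$, the estimate follows from the divisor bound.

We also use stationary phase in the following form (see [GK, Ch. 3]). Let $D\ll L$. On an interval of length $O(L)$, let $f$ be real with $f'(y_*)=0$, $|f''|\asymp D^{-2}$ and $f^{(2+i)}\ll D^{-2}L^{-i}$ for $i=1,2$. Let $g^{(i)}\ll L^{-i}$ for $i\le2$. Then on any subinterval,
$$\int_{y_0}^{y_1}g\,e(f)=\mathbf 1_{y_0<y_*\le y_1}\frac{g(y_*)\,e(f(y_*)\pm\frac18)}{|f''(y_*)|^{1/2}}+O\Big(\sum_{i=0,1}\frac D{1+|y_i-y_*|/D}\Big),\tag{4.2}$$
where $\pm$ is the sign of $f''$.

### 4.2. The test vector

Fix $F\in C_c^\infty((0,\infty))$ with $F=1$ on $[\frac12,9]$. Jacquet proved that the Kirillov model of an irreducible unitary generic representation of $\mathrm{GL}_3(\mathbb R)$ contains every smooth equivariant function on $\mathrm{GL}_2(\mathbb R)$ with compact support modulo the upper unipotent group [Ja, Proposition 5]. So such a representation has a smooth Whittaker function $W$, for the character $e(x_1+x_2)$, with
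$$W(\operatorname{diag}(g,1))=e(g_{12}/g_{22})\,F(-\det g)\,F(g_{22})\,F(1+g_{21})\qquad(g\in\mathrm{GL}_2(\mathbb R)).\tag{4.3}$$

For a smooth function $\varphi$ on $U(\mathbb Z)\backslash\mathrm{GL}_3(\mathbb R)$ and $n\in\mathbb Z$, put
$$\varphi_n(g)=\int_{[0,1]^3}\varphi(u(x_1,x_2,x_3)g)\,e(-nx_1-x_2)\,dx.$$
We need a function $\varphi'$ that is left invariant under $U(\mathbb Z)$, $\operatorname{diag}(\mathrm{SL}_2(\mathbb Z),1)$ and positive scalars, and satisfies
$$\varphi'_n(g)=\frac{\lambda(|n|)}{|n|}\,W(\operatorname{diag}(n,1,1)g)\qquad(n\ne0).\tag{4.4}$$
For $\lambda=\lambda_\pi$, take the vector of $\pi$ with Whittaker function $W$ at infinity and the essential vector at every finite place [JPSS, Ma], and restrict it to $\mathrm{GL}_3(\mathbb R)$. For $\lambda=d_3$, we construct $\varphi'$ in §4.4.

Put $\varphi=\mathcal D\varphi'$, where
$$\mathcal D=(2\pi i)^{-3}\big(E_{13}E_{23}(E_{11}-E_{22})+E_{23}^2E_{12}-E_{13}^2E_{21}\big).$$
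At a point $\operatorname{diag}(g,1)$, the operators $E_{13}$ and $E_{23}$ act on $\varphi'_n$ and its derivatives as multiplication by $2\pi ig_{21}$ and $2\pi ig_{22}$. Also
$$g_{21}g_{22}(E_{11}-E_{22})+g_{22}^2E_{12}-g_{21}^2E_{21}=(\det g)\,g^{-1}E_{12}\,g.$$
Hence
$$\varphi_n(\operatorname{diag}(g,1))=n\det g\cdot\varphi'_n(\operatorname{diag}(g,1))\qquad(n\in\mathbb Z).\tag{4.5}$$
In particular, $\mathcal D$ removes the term $n=0$, which is present for Eisenstein series.

### 4.3. The period identity

Let $R$ be large, put $\delta=\operatorname{diag}(-q,1,1)$, and define
$$\mathcal W(y)=\int_0^1\!\!\int_0^1\varphi(u(y,x_2,x_3)\delta\mathbf a)\,e(-x_3)\,dx_2\,dx_3.$$
Multiply the argument on the left by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$, which conjugates $u(0,x_2,x_3)$ to $u(0,x_3,-x_2)$. Dividing by the scalar $R$ and expanding in a Fourier series gives
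$$\mathcal W(y)=\sum_{n\in\mathbb Z}\varphi_n(\operatorname{diag}(g_y,1)),\qquad g_y=\begin{pmatrix}0&-1/R\\-q/R^2&y/R\end{pmatrix}.$$
By (4.3)–(4.5),
$$\mathcal W(y)=-\frac q{R^3}\,F\Big(\frac yR\Big)\sum_{n\ge1}\lambda(n)\,F\Big(\frac{qn}{R^3}\Big)\,e\Big(-\frac ny\Big).\tag{4.6}$$

On the other hand, $u(m,0,0)\,u(x_1,x_2,x_3)=u(x_1+m,x_2,x_3+mx_2)$. Computing Fourier coefficients in $x_2$ therefore gives
$$\int_0^1\varphi(u(x_1,x_2,x_3)\delta\mathbf a)\,e(-x_3)\,dx_3=\sum_{m\in\mathbb Z}e(mx_2)\,\mathcal W(x_1+m).\tag{4.7}$$

Define
$$\mu(b)=\int_{\mathbb R}e\Big(-\frac{y^2}{2q}-by\Big)\mathcal W(y)\,dy.$$
Since $q$ is rational, the function $m\mapsto e(-m^2/2q)$ is periodic on $\mathbb Z$. Write it as a finite sum $\sum_\rho\kappa_\rho e(\rho m)$ with $\rho\in\mathbb Q$. Fix $w_0\in C_c^\infty(\mathbb R)$ with $\sum_mw_0(x+m)=1$. Writing $y=x+m$ and using (4.7), we get
$$\mu(b)=\sum_\rho\kappa_\rho\iint w_0(x)w_0(z)\,e\Big(-\frac{x^2}{2q}-bx-z\Big)\,\varphi\Big(u\big(x,\rho-b-\tfrac xq,z\big)\delta\mathbf a\Big)\,dx\,dz.$$
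For $g\in G$, put $\varphi^\rho(g)=\varphi(u(0,\rho,0)\delta g)$. Replacing $(x,z)$ by $(-qx,-qz)$ gives
$$\mu(b)=q^2\sum_\rho\kappa_\rho\iint w_0(-qx)w_0(-qz)\,e\big(q(z-\tfrac12x^2+bx)\big)\,\varphi^\rho\big(u(x,x-b,z)\mathbf a\big)\,dx\,dz.$$
Multiply by a unimodular function of $b$ that makes the left side nonnegative, and integrate over $|b|\le B$. This yields
$$\int_{-B}^B|\mu(b)|\,db=\sum_\rho\kappa_\rho\int_Uw(u)\varphi^\rho(u\mathbf a)\,du,\tag{4.8}$$
where $w$ satisfies the hypotheses of Theorem 4, because $b=x_1-x_2$ is invariant under $V$.

We claim that
$$\frac1B\int_{-B}^B|\mu(b)|\,db\ll R^{-\eta+\varepsilon}\qquad(R^{-1}\le B\le K^{-1}).\tag{4.9}$$
In the cuspidal case, each $\varphi^\rho$ is independent of $R$ and is invariant under a congruence subgroup $\Gamma$, since $u(0,\rho,0)\delta$ is rational. It is a smooth vector in a copy of $\pi_\infty|_G$ in $L^2(\Gamma\backslash G)$. So (4.9) follows from Theorem 4 with $\theta=\vartheta+\varepsilon$.

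### 4.4. The case of $d_3$

Let $E_\nu$, where $\nu_1+\nu_2+\nu_3=0$, be the spherical minimal parabolic Eisenstein series of level one, normalized so that imaginary $\nu$ are unitary. We use the following standard facts [Bu, MW].

1. $E_\nu(g)$ is holomorphic for $\nu$ near $0$, and $E_\nu(g)\ll\|g\|^A$ on $G$ uniformly there.
2. For $n\ne0$,
$$(E_\nu)_n(g)=\prod_{i<j}\zeta(1+\nu_i-\nu_j)^{-1}\,\frac{\lambda_\nu(|n|)}{|n|}\,W_\nu(\operatorname{diag}(n,1,1)g).$$
Here $\lambda_\nu$ and the spherical Whittaker function $W_\nu$ are holomorphic in $\nu$, with $\lambda_0=d_3$ and $W_0\ne0$.
3. Let $\mathcal N$ be a small disc about $0$ in the plane of imaginary $\nu$. For measurable $\psi$ with $|\psi|\le1$, the wave packet $\int_{\mathcal N}\psi(\nu)E_\nu\,d\nu$ has norm $O(1)$ and lies in a fixed tempered subrepresentation of $L^2(\mathrm{SL}_3(\mathbb Z)\backslash G)$.

The principal series at $\nu=0$ is irreducible, unitary and generic, so its Whittaker model contains a function $W$ as in (4.3). By the Casselman–Wallach theorem [BK], $W=\mathsf R(f)W_0$ for some rapidly decreasing Schwartz function $f$ on $G$. Here $\mathsf R(f)$ denotes right convolution.

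Choose a homogeneous third-order differential operator $\partial$ in $\nu$, with constant coefficients, such that $\partial\prod_{i<j}(\nu_i-\nu_j)=1$. By fact 2, the function
$$\varphi'=\partial\,\mathsf R(f)E_\nu\big|_{\nu=0}$$
satisfies (4.4) with $\lambda=d_3$. Each integral on the right of (4.8) then equals $B\,\partial\mathcal M(0)$, where
$$\mathcal M(\nu)=\frac1B\int_Uw(u)\,\big(\mathcal D\,\mathsf R(f)E_\nu\big)^\rho(u\mathbf a)\,du.$$

By fact 1, $\mathcal M$ is holomorphic and $O(R^A)$ on a fixed neighborhood of $0$. After we apply $\mathcal D\,\mathsf R(f)$ and the rational left translation, the wave packets in fact 3 lie in a fixed tempered subrepresentation of some $L^2(\Gamma\backslash G)$ and have bounded Sobolev norms. Choose $\psi$ with $\psi\mathcal M=|\mathcal M|$. Theorem 4 then gives
$$\int_{\mathcal N}|\mathcal M(\nu)|\,d\nu\ll R^{-4/7+\varepsilon}.$$

Let $r=R^{-\varepsilon}$. For $|\nu|\le r$, the function $\mathcal M$ differs by $O(R^{-1})$ from a Taylor polynomial of degree $O_\varepsilon(1)$. All norms on polynomials of bounded degree are equivalent, so rescaling gives
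$$|\partial\mathcal M(0)|\ll r^{-5}\int_{\mathcal N}|\mathcal M(\nu)|\,d\nu+r^{-3}R^{-1}\ll R^{-4/7+6\varepsilon}.$$
This proves (4.9) for $d_3$.

### 4.5. Extracting the sum

For $R\le R'\le2R$, put $y_n=(qn)^{1/3}$ and
$$\Sigma=\sum_{R<y_n\le R'}\lambda(n)e(\alpha n^{2/3}),\qquad \mathcal J(\tau)=\int_{R+\tau}^{R'+\tau}e\Big(-\frac{y^2}{2q}\Big)\mathcal W(y)\,dy.$$
Insert (4.6). The phase $-n/y-y^2/2q$ is stationary at $y_n$, where it has value $\alpha n^{2/3}$ and second derivative $-3/q$. Apply (4.2) with $D=1$ and $L=R$. The estimate (4.1), with $X=R^3$, controls both the error terms and the shift of the endpoints by $\tau$. We obtain
$$\mathcal J(\tau)=C_qR^{-3}\Sigma+O(R^{-3/5+\varepsilon})\qquad(|\tau|\le R^{2/5}),\tag{4.10}$$
with a constant $C_q\ne0$. Trivially, $\mathcal J(\tau)\ll R^{1+\varepsilon}$ for all $\tau$.

Fix a Schwartz function $\xi$ with integral $1$ whose Fourier transform is supported in $[-1,1]$. By Fourier inversion,
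$$\int_{\mathbb R}\frac1K\,\xi\Big(\frac\tau K\Big)\mathcal J(\tau)\,d\tau=\int_{|b|\le1/K}\omega(b)\mu(b)\,db,\qquad\text{where }\omega(b)\ll\min(R,|b|^{-1}).$$
The right side is $O(R^{-\eta+\varepsilon})$ by (4.9) and dyadic summation. On the left, the range $|\tau|>R^{2/5}$ is negligible, because $K=R^{2/7}$. Since $\eta<3/5$, (4.10) gives $\Sigma\ll R^{3-\eta+\varepsilon}$. Summing dyadically,
$$\sum_{n\le X}\lambda(n)e(\alpha n^{2/3})\ll X^{1-\eta/3+\varepsilon}.$$
As $1-\eta/3=(16+4\vartheta)/21$, this is Theorem 3. ∎

## 5. Proofs of Theorems 1 and 2

The reduction to Theorem 3 is classical; compare [BGM, §4]. Let $L(s)$ be $L(s,\pi)$ or $\zeta(s)^3$, and let $Z_L$ be $Z_\pi$ or $Z^3$ accordingly. In the second case $N=1$ and $\beta=27/28$.

By our normalization, the imaginary parts of the archimedean parameters sum to zero. For bounded $\sigma$ and large $t$, Stirling's formula gives
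$$\mathcal G(\sigma+it)^{-1/2}=\omega_0\Big(\frac{Nt^3}{(2\pi)^3}\Big)^{(\sigma-1/2)/2}\Big(\frac{Nt^3}{(2\pi e)^3}\Big)^{it/2}\big(1+O(t^{-1})\big),\qquad|\omega_0|=1.$$

Let $T\le T'\le2T$ with $T$ large. Move the integral of $\mathcal G(s)^{-1/2}L(s)$ from $\sigma=\frac12$ to $\sigma=1+\varepsilon$. By the convexity bound, the horizontal segments contribute $O(T^{3/4+\varepsilon})$. With $t_n=2\pi(n^2/N)^{1/3}$, we find
$$\int_T^{T'}Z_L(t)\,dt=\omega_0\sum_{n\ge1}\frac{\lambda(n)}{\sqrt n}\int_T^{T'}\Big(\frac t{t_n}\Big)^{\frac32(\sigma-\frac12)}e\Big(\frac{3t}{4\pi}\log\frac t{et_n}\Big)dt+O(T^{3/4+\varepsilon}).$$

The terms with $t_n\notin[T/2,3T]$ contribute $O(T^{3/4+\varepsilon})$, by the first derivative test. To the others apply (4.2) with $D=\sqrt T$ and $L=T$. By (4.1) with $X=T^{3/2}$, the errors total $O(T^{1/2}X^{-1/2}X^{4/5+\varepsilon})=O(T^{19/20+\varepsilon})$. Hence, for a constant $C$,
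$$\int_T^{T'}Z_L(t)\,dt=C\sum_{T<t_n\le T'}\frac{\lambda(n)}{n^{1/6}}\,e\big(-\tfrac32N^{-1/3}n^{2/3}\big)+O(T^{19/20+\varepsilon}).$$

By Theorem 3 and partial summation, the sum is
$$\ll X^{5/6-\eta/3+\varepsilon}\ll T^{5/4-\eta/2+\varepsilon}=T^{\beta+\varepsilon}.$$
Since $19/20<27/28\le\beta$, dyadic summation gives $\int_0^TZ_L(t)\,dt\ll T^{\beta+\varepsilon}$. This proves Theorem 2 and the first assertion of Theorem 1.

Finally, let $Y=T^{\beta+2\varepsilon}$ with $\varepsilon$ small. Moving the contour to $\sigma=2$ and using the convexity bound gives
$$\int_T^{T+Y}L(\tfrac12+it,\pi)\,dt=Y+O(T^{3/4+\varepsilon}).$$
So for large $T$,
$$\int_T^{T+Y}|Z_\pi(t)|\,dt\ge\frac Y2,\qquad\text{whereas}\qquad\int_T^{T+Y}Z_\pi(t)\,dt\ll T^{\beta+\varepsilon}=o(Y).$$
Therefore $Z_\pi$ changes sign in $[T,T+Y]$. A sign change is a zero of odd order of $L(s,\pi)$ on the critical line. ∎
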